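\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ep}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{Cubic Weyl Sums Below $N^{3/4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We improve Weyl's bound $N^{3/4+\ep}$ for cubic exponential sums. If $\alpha$
is a real algebraic irrational, or more generally has irrationality exponent
less than 3, we show that
\[\sum_{n\le N}e(\alpha n^3+\beta n^2+\gamma n)\ll_\alpha
N^{3/4-c/\log\log N}\]
for some $c>0$, uniformly in $\beta$ and $\gamma$. For all such $\alpha$ outside
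a set of Hausdorff dimension zero we obtain $N^{3/4-\delta}$ with
$\delta=\delta(\alpha)>0$. The results are unconditional, and need no
information on how the denominators of approximations to $\alpha$ factorize.
\end{abstract}

\maketitle

\section{Introduction}
Our subject is the cubic Weyl sum, which we treat uniformly in its lower
coefficients. With $e(x)=\exp(2\pi ix)$ we put
\[W(\alpha,N)=\sup_{\beta,\gamma\in\R}\;\max_{I}
\left|\sum_{n\in I}e(\alpha n^3+\beta n^2+\gamma n)\right|,\]
the maximum being over intervals $I\subseteq(0,N]$. The method of Weyl
\cite{Weyl} gives
\begin{equation}\label{WB}
W(\alpha,N)\ll_\ep N^{3/4+\ep}
\end{equation}
if $|\alpha-a/q|\le q^{-2}$ with $(a,q)=1$ and $N\le q\le N^2$. By Roth's theorem
this covers every real algebraic irrational once $N$ is large.

For general $\alpha$ little more has been known. Vaughan \cite{Vcubes} showed
that for the sum $\sum e(\alpha n^3)$ the factor $N^\ep$ may be replaced by a
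positive power of $\log N$. Kerr \cite{Kerr} improved Weyl's inequality for
$\alpha=a/q$ with $N^{2+\ep}\le q\le N^{3-\ep}$, a range in which both bounds
exceed $N^{3/4}$. Heath-Brown \cite{HB3} reached the exponent $5/7+\ep$ for
$\sum e(\alpha n^3)$ when $\alpha$ is a quadratic irrational, assuming the
$abc$-conjecture. In \cite{HB4} he lowered the quartic exponent from $7/8$ to
$5/6$ for the same $\alpha$, unconditionally. Both of his papers depend on very
good approximations $a/q$ in which $q$ has factors of prescribed sizes, and
these are not available in general. The introduction to \cite{FG} describes the
present position.

We prove two results which require no special arithmetic structure.

\begin{theorem}\label{alg}
There is an absolute constant $c>0$ such that
\[W(\alpha,N)\ll_\alpha N^{3/4}\exp\left(-c\frac{\log N}{\log\log N}\right)\]
for every real algebraic irrational $\alpha$.
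\end{theorem}

\begin{theorem}\label{dim}
There is a set $\mathcal{X}\subset\R$ of Hausdorff dimension zero with the
following property. If $\alpha\notin\mathcal{X}$ is irrational, with
irrationality exponent less than $3$, then
\[W(\alpha,N)\ll_\alpha N^{3/4-\delta}\]
for some $\delta=\delta(\alpha)>0$.
\end{theorem}

These come from estimates for a single value of $N$. Their only hypothesis is
Weyl's, with the range for $q$ slightly shortened:
\begin{equation}\label{M}
|\alpha-a/q|\le q^{-2},\qquad (a,q)=1,\qquad N^{1+\eta}\le q\le N^{2-\eta}.
\end{equation}

\begin{theorem}\label{all}
Let $0<\eta\le 1/2$. If \eqref{M} holds for some $a$ and $q$, then
\[W(\alpha,N)\ll_\eta N^{3/4}
\exp\left(-\frac{\eta\log N}{50000\log\log N}\right).\]
\end{theorem}

\begin{theorem}\label{few}
Let $0<\ep\le\eta\le 1/2$, and let $N$ be large in terms of $\ep$ and $\eta$.
There is a union $\cE(N)$ of at most $N^\ep$ intervals, each of length $N^{-3}$,
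such that
\[W(\alpha,N)\le N^{3/4-10^{-8}\ep^2}\]
for every $\alpha\in[0,1)\setminus\cE(N)$ which satisfies \eqref{M} for some $a$
and $q$.
\end{theorem}

Moving $\alpha$ by $N^{-3}$ alters $W(\alpha,N)$ by at most a bounded factor. So
there are about $N^3$ essentially different coefficients, and Theorem \ref{few}
saves a power of $N$ for all those satisfying \eqref{M}, with at most $N^\ep$
exceptions. We have not been able to show that there are no exceptions. For a
prescribed number such as $2^{1/3}$ the exponent $3/4$ therefore remains, with
the saving of Theorem \ref{alg}. We have made no attempt to optimize the
numerical constants.

The proofs start, as in \cite{HB4}, from the $q$-analogue of van der Corput's
$AB$-process. However the shifts in our $A$-process are multiples of a number
$m=dp$ which is unrelated to $q$, and we average over $d$ and over the prime $p$.
This leads to quadratic sums with leading coefficient $6\alpha dph$. They
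typically have size $N^{1/2}$, which accounts for \eqref{WB}, so we need
cancellation between them. For the $B$-process we approximate $6\alpha h$ by a
fraction, separately for each $h$. After the values of $h$ have been sorted into
a moderate number of classes, each quadratic sum becomes a function of
$t_h\bmod p$, where $t_h$ is a rational number of height about $N$. The functions
belonging to different $d$ are almost orthogonal. Distinct rationals are
congruent modulo few primes, and this proves Theorem \ref{all} when $d$ runs over
the divisors of a product of many small primes.

For Theorem \ref{few} we use Young's large sieve for rationals \cite{Young}. It
shows that, up to small powers of $N$, at most $N$ rationals $t$ can behave
badly. A single exceptional $\alpha$ already supplies about $N$ of them, so there
can be very few exceptional $\alpha$. This count also shows why the method stops
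short of excluding them altogether.

Several of these steps have precedents. Iwaniec \cite{Iw} used positivity to
introduce an average over an auxiliary modulus. Poisson summation and reciprocity
are applied after one differencing by Kerr \cite{Kerr}, who builds on work of
Enflo. Our sorting of the fractions resembles that in the method of Bombieri and
Iwaniec \cite{BI}, and our count of congruent pairs is that of Gallagher's larger
sieve \cite{Gal}. The quadratic sums are values of a theta function at the points
on closed horocycles studied by Marklof and Str\"ombergsson \cite{MS}. The recent
preprint \cite{PC} proves the equidistribution of such points, with an
application to the pair correlation of $\alpha n^2$, by Hecke averages and a
determinant estimate. These ingredients are close in spirit to those of Theorem
\ref{all}. A saving of the same shape, also coming from many small primes,
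appears in the work of Croot, Mao, Pohoata, Sheffer and Yip \cite{CMPSY} on Sidon
sets.

We write $e_m(x)=e(x/m)$. A bar over an integer inside $e_m$ denotes its inverse
modulo $m$, and $\E$ denotes the average over a finite set.

\section{The van der Corput $A$-Process}
From here until the end of Section \ref{LSsec} we assume \eqref{M} and take $N$
to be large. We use parameters satisfying
\begin{equation}\label{par}
1\le D\le V^{1/2},\qquad V\le P^{1/40},\qquad P\le N^{\eta/100},
\end{equation}
where $V$ and $P$ are fixed positive powers of $N$. Implied constants and terms
$o(1)$ may depend on $\eta$ and on these two exponents, but not on the
coefficients of the polynomial. Let $\cD$ be a non-empty set of square-free
integers in $(D,2D]$, let $\cP$ be the set of primes in $(P,2P]$, and put
\[H=\left\lceil\frac{N\log N}{DP}\right\rceil.\]
The letters $d,p,h$ run over $\cD$, $\cP$ and $\{1,\dots,H\}$ unless another
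range is shown.

If $|\alpha-a/q|\le q^{-2}$ and $(a,q)=1$ then
\begin{equation}\label{sep}
\|u\alpha\|\ge (2q)^{-1}\qquad(0<|u|\le q/2).
\end{equation}
Splitting into blocks of length $q/2$ we deduce that
\begin{equation}\label{bohr}
\#\{1\le u\le U:\|u\alpha\|\le\theta\}\ll (U/q+1)(q\theta+1)
\end{equation}
and
\begin{equation}\label{minsum}
\sum_{1\le u\le U}\min(N,\|u\alpha\|^{-1})\ll (U/q+1)(N+q\log q).
\end{equation}

Given $\beta$ and $\gamma$, we define
\[\phi(r)=N^{-1/2}e(2\alpha r^3+2\gamma r)\sum_{n\in\Z}
\exp\left(-2\pi\frac{n^2+r^2}{N^2}\right)e(6\alpha rn^2+4\beta rn).\]

\begin{lemma}\label{L1}
For some choice of $\beta$ and $\gamma$ we have
\[W(\alpha,N)^2\ll N^{3/2}(\log N)^3
\left\{N^{-1/4}+\E_{h,p}\left|\E_d\,\phi(dph)\right|\right\}.\]
\end{lemma}
\begin{proof}
Let
\[T(\beta,\gamma)=\sum_{n\in\Z}\exp(-\pi n^2/N^2)e(\alpha n^3+\beta n^2+\gamma n).\]
For an interval $I\subseteq(0,N]$ we have
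\[\sum_{n\in I}e(\alpha n^3+\beta n^2+\gamma n)
=\int_0^1T(\beta,\gamma+\theta)\sum_{n\in I}\exp(\pi n^2/N^2)e(-n\theta)\,d\theta.\]
The last sum is $O(\min(N,\|\theta\|^{-1}))$ by partial summation. Choosing
$\beta,\gamma$ to maximize $|T|$, we obtain $W(\alpha,N)\ll|T|\log N$.

Now split $T$ into residue classes modulo $2m$, where $m=dp$, and apply Cauchy's
inequality. Two integers in the same class may be written uniquely as $n+mh$ and
$n-mh$ with $n,h\in\Z$. Hence
\[\frac{|T|^2}{8DP}\le\frac{|T|^2}{2m}\le N^{1/2}\sum_{h\in\Z}\phi(mh).\]
Here $\phi(-r)=\overline{\phi(r)}$ and $\phi(r)\ll N^{1/2}\exp(-2\pi r^2/N^2)$, so
the terms with $h=0$ or $|h|>H$ contribute $O(N)$ to the right-hand side. We
average over $d$ and $p$, and only then take absolute values. This gives
\[|T|^2\ll DPN+DPHN^{1/2}\,\E_{h,p}\left|\E_d\,\phi(dph)\right|,\]
which suffices, since $DP\le N^{1/4}$ and $DPH\ll N\log N$.
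\end{proof}

Weyl's own argument controls $\phi$ in mean square, and will allow us to discard
sparse sets of triples $(d,p,h)$.

\begin{lemma}\label{L2}
We have
\[\E_{d,p,h}|\phi(dph)|^2\le N^{o(1)}D/|\cD|.\]
\end{lemma}
\begin{proof}
Differencing the sum over $n$ gives
\[N|\phi(r)|^2\ll\sum_{u\in\Z}\exp(-\pi u^2/N^2)\min(N,\|12\alpha ru\|^{-1}).\]
We sum over $1\le r\le 5N\log N$. The terms with $u=0$ or $|u|>N\log N$ contribute
$O(N^2\log N)$. The others contribute at most $N^{2+o(1)}$, by the divisor bound
and \eqref{minsum}. Thus $\sum_r|\phi(r)|^2\le N^{1+o(1)}$. Each $r$ has at most
$N^{o(1)}$ representations as $dph$, and the number of triples is
$|\cD||\cP|H\gg N|\cD|/D$.
\end{proof}

\section{The van der Corput $B$-Process}
We first choose the fractions at which Poisson summation will be applied.

\begin{lemma}\label{L3}
Let $L\le V$ be a positive integer. For all but at most $HV^{-1}N^{o(1)}$ values
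of $h$ there are coprime integers $b,c$ with $(c,2L)=1$ and
\begin{equation}\label{bc}
NP^{1/2}<c\le 3VNP^{1/2},\qquad
\left|6\alpha h-\frac bc\right|\le\frac{3V}{PN^2}.
\end{equation}
\end{lemma}
\begin{proof}
Put $C=NP^{1/2}$ and $x=6\alpha h$. We discard $h$ if $\|vx\|<(CV)^{-1}$ for some
positive integer $v\le C$. By \eqref{bohr} with $u=6hv$, and the divisor bound,
the number discarded is at most
\[N^{o(1)}\left(\frac{HC}{q}+1\right)\left(\frac{q}{CV}+1\right)
=HN^{o(1)}\left(\frac1V+\frac Cq+\frac{q}{HCV}+\frac1H\right).\]
Each term in the last bracket is at most $1/V$, by \eqref{M} and \eqref{par}.

For any other $h$, the number $x$ has consecutive convergents $b_1/c_1$ and
$b_2/c_2$ with $c_1\le C<c_2$. Both satisfy $|c_ix-b_i|\le 1/c_2$, and the case
$i=1$ shows that $c_2\le CV$. Let $v\le 2L$ be the product of the primes which
divide $2L$ but not $c_2$, and take $b=b_2+vb_1$ and $c=c_2+vc_1$. Then $(b,c)=1$.
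Since $(c_1,c_2)=1$, each prime factor of $2L$ divides exactly one of $c_2$ and
$vc_1$, so that $(c,2L)=1$. Finally $C<c\le 3CV$ and $|cx-b|\le 3V/C$.
\end{proof}

We call the surviving values of $h$ \emph{regular}, and fix $b=b_h$ and $c=c_h$
for each of them. We define $g=g_h$ and the reduced fraction $t_h$ by
\[4bg\equiv-1\pmod c,\qquad 0<g<c,\qquad t_h=g/c.\]
The fraction $t_h$ determines $b/c$ modulo 1. By \eqref{bc},
\begin{equation}\label{det}
t_h\text{ determines }6\alpha h\text{ modulo }1\text{ to within }N^{-2}.
\end{equation}
In view of \eqref{sep}, the fractions $t_h$ are therefore distinct. When
$p\nmid c$ we regard $t_h$ as a residue class modulo $p$.

Next we record the real parameters on which the transformed sum depends. Let
$s=\lfloor 4\beta hc\rfloor$, and put
\[\lambda(h)=\left(\frac hH,\ \{2\alpha h^3\},\
\Big\{2\gamma h+\frac{gs^2}{c}\Big\},\ \Big\{\frac{2gs}{c}\Big\},\ \frac gc,\
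\{4\beta hc\},\ \frac cN,\ N^2\Big(6\alpha h-\frac bc\Big)\right),\]
where braces denote fractional parts. This point lies in
\[\Lambda=[0,1]^6\times[P^{1/2},3VP^{1/2}]\times[-3V/P,3V/P].\]
We partition $\Lambda$, once and for all, into at most $P^{72}$ boxes whose sides
have length at most $P^{-9}$. For $\lambda\in\Lambda$, $m=dp$ and $j\in\Z$ we
write $z=1-im\lambda_8$ and
\begin{align*}
w(m,j;\lambda)={}&\exp\left(-2\pi(mH\lambda_1/N)^2\right)
e\left(m^3\lambda_2+m\lambda_3+j\lambda_4+j^2\lambda_5/m\right)\\
&\times(2\lambda_7z)^{-1/2}
\exp\left(-\frac{\pi(j-m\lambda_6)^2}{2\lambda_7^2z}\right),
\end{align*}
with the principal square root. If $K=\lambda_7|z|$ then
\begin{equation}\label{wb}
|w(m,j;\lambda)|\le(2K)^{-1/2}\exp\left(-\frac{\pi(j-m\lambda_6)^2}{2K^2}\right),
\qquad P^{1/2}\le K\ll V^{5/2}P^{1/2}.
\end{equation}

Let $h$ be regular with $(d,c_h)=1$, and let $\lambda^*$ be the centre of the box
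containing $\lambda(h)$. With $J=V^3P^{1/2}$ we define a function of $y\bmod p$ by
\[\Phi_{d,p,h}(y)=\sum_{|j-dp\lambda_6^*|\le J}\psi_j\,e_p(-\overline{d}j^2y),
\qquad
\psi_j=\left(\frac dc\right)e_d(-g\,\overline{cp}\,j^2)\,w(dp,j;\lambda^*).\]
It is essential for what follows that \emph{this function depends on
$\alpha,\beta,\gamma$ and $h$ only through the box and the residues of $g$ and
$c$ modulo $4d$.}

\begin{lemma}\label{L4}
If $h$ is regular and $(dp,c_h)=1$, then
\[\phi(dph)=\kappa_{p,h}\,\Phi_{d,p,h}(t_h)+O(P^{-1}),\]
where $\kappa_{p,h}$ has modulus $1$ and does not depend on $d$.
\end{lemma}
\begin{proof}
Write $m=dp$ and $\lambda=\lambda(h)$. The sum over $n$ in $\phi(mh)$ is
\[\sum_{n\in\Z}e_c(bmn^2)\exp(-2\pi zn^2/N^2)e(4\beta hmn).\]
By Poisson summation modulo $c$ this equals
\[\frac{N}{c(2z)^{1/2}}\sum_{l\in\Z}
\exp\left(-\frac{\pi N^2(l/c-4\beta hm)^2}{2z}\right)
\sum_{n\bmod c}e_c(bmn^2+ln).\]
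Since $(c,2bm)=1$, the Gauss sum is
$\epsilon_c\left(\frac{bm}{c}\right)c^{1/2}e_c(g\overline{m}l^2)$, where
$\epsilon_c$ is $1$ or $i$ according as $c\equiv 1$ or $3\pmod 4$. We put
$l=ms+j$. Then $l/c-4\beta hm=(j-m\lambda_6)/c$, and reciprocity gives
\[e_c(g\overline{m}l^2)=e_c(mgs^2+2gsj)\,e\left(\frac{gj^2}{mc}\right)
e_m(-g\overline{c}j^2).\]
We arrive at the identity
\[\phi(mh)=\epsilon_c\left(\frac{bm}{c}\right)
\sum_{j\in\Z}w(m,j;\lambda)\,e_m(-g\overline{c}j^2).\]

Throughout $\Lambda$ we have $\lambda_7\ge 1$ and $|z|\ge 1$, and also $m\le P^2$.
Each first derivative of $w$ with respect to $\lambda$ is therefore at most
$O(P^6\{1+(j-m\lambda_6)^2\})$ times the bound in \eqref{wb}. The sum of this
over $j$ is $O(P^6K^{5/2})=O(P^8)$. We may thus replace $\lambda$ by $\lambda^*$
with an error $O(P^{-1})$. The terms with $|j-m\lambda_6^*|>J$ are then negligible,
as $J/K\gg V^{1/2}$. Finally
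\[e_m(-g\overline{c}j^2)=e_d(-g\,\overline{cp}\,j^2)\,
e_p(-\overline{d}j^2g\overline{c}),\]
which gives the result with $\kappa_{p,h}=\epsilon_c\left(\frac{bp}{c}\right)$.
\end{proof}

Our cancellation comes from the second of the following estimates.

\begin{lemma}\label{L5}
Let $\Phi=\Phi_{d,p,h}$ and $\Phi'=\Phi_{d',p,h}$ with $d\ne d'$. Then, averaging
over $y\bmod p$, we have
\[\E_y|\Phi(y)|^2\ll 1,\qquad
\E_y\Phi(y)\overline{\Phi'(y)}\ll P^{-1/4},\qquad
\E_y|\Phi(y)|^4\ll V^{13}.\]
\end{lemma}
\begin{proof}
By \eqref{wb} we have $|\psi_j|\le P^{-1/4}$ and $\sum|\psi_j|^2\ll 1$. Since
$4J<p$, each residue class modulo $p$ contains $j^2$ for at most two of the
relevant $j$. This proves the first bound.

The second average is at most $P^{-1/2}$ times the number of solutions of
\[d'j^2\equiv dj'^2\pmod p\]
in a certain square of side $2J$. The integer solutions of this congruence form a
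union of at most two lattices. If $(u,v)$ is a non-zero point of one of them,
then $d'u^2-dv^2$ is a multiple of $p$, and it is non-zero because $dd'$ is not a
square. Hence $\max(|u|,|v|)\ge(p/2D)^{1/2}$. Wherever the square is situated, it
therefore contains $O(J^2D/P)=O(V^7)$ solutions, and $V^7\le P^{1/4}$.

The third average is at most $P^{-1}$ times the number of solutions of
$j_1^2-j_2^2\equiv j_3^2-j_4^2\pmod p$. Factorizing, we are led to
\[u_1v_1\equiv u_2v_2\pmod p,\]
with $|u_i|\le 2J$ and with the $v_i$ in an interval of length $4J$. For fixed
$u_1,u_2$ we subtract one solution $(v_1,v_2)$ from all the others. It then
suffices to count solutions in which all four variables have modulus at most
$4J$. There are $O(J^2)$ with $u_1v_1=0$. Otherwise each pair $u_2,v_2$ allows
$O(J^2/p)$ values for $u_1v_1$, each with at most $N^{o(1)}$ factorizations. The
total is at most $N^{o(1)}J^4/P\ll V^{13}P$.
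\end{proof}

\section{The Larger Sieve}
In this section we let $d$ run over divisors of a single number $L$, so that all
the functions $\Phi_{d,p,h}$ can be fixed at once by prescribing residues modulo
$4L$.

\begin{proof}[Proof of Theorem \ref{all}]
Take $P=N^{\eta/100}$ and $V=P^{1/40}$. Let $L$ be the product of the first
$\omega$ primes, with $\omega$ as large as possible subject to $L\le V^{1/2}$. By
the prime number theorem,
\[\omega\sim\frac{\eta\log N}{8000\log\log N}.\]
We may choose $D$ with $1\le D\le L$ so that the set $\cD$ of divisors of $L$ in
$(D,2D]$ has $|\cD|\gg 2^\omega/\log N$. We use Lemma \ref{L3} with this $L$.

We must bound $\E_{h,p}|\E_d\phi(dph)|$. The pairs $(h,p)$ for which $h$ is not
regular, or $p\mid c_h$, form a proportion at most $V^{-1}N^{o(1)}$ of the whole.
By Cauchy's inequality and Lemma \ref{L2} they contribute at most
$V^{-1/4}N^{o(1)}$.

We sort the regular $h$ into at most $P^{73}$ classes $\cC$, according to the box
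containing $\lambda(h)$ and the residues of $g_h$ and $c_h$ modulo $4L$. For each
$p$ the function $\Psi_p=\E_d\Phi_{d,p,h}$ is the same for all $h$ in a given
class. Lemma \ref{L5} shows that
\[\sum_p\sum_{y\bmod p}|\Psi_p(y)|^2\ll P^2\left(|\cD|^{-1}+P^{-1/4}\right)
\ll P^2/|\cD|.\]
Let $\nu_p(y)$ be the number of $h\in\cC$ with $p\nmid c_h$ and
$t_h\equiv y\pmod p$. If $h\ne h'$ then $g_hc_{h'}-g_{h'}c_h$ is a non-zero integer
of modulus at most $N^3$, and so has $O(\log N)$ prime factors. Thus
\[\sum_p\sum_{y\bmod p}\nu_p(y)^2\ll P|\cC|+|\cC|^2\log N\ll(|\cC|+P)^2\log N.\]
Cauchy's inequality now gives
\[\sum_{h\in\cC}\;\sum_{p\nmid c_h}|\Psi_p(t_h)|
=\sum_p\sum_{y\bmod p}\nu_p(y)|\Psi_p(y)|
\ll P(|\cC|+P)\left(\frac{\log N}{|\cD|}\right)^{1/2}.\]
The sum of $|\cC|+P$ over all classes is at most $H+P^{74}\ll H$. We divide by
$H|\cP|$ and use Lemma \ref{L4}, obtaining
\[\E_{h,p}|\E_d\phi(dph)|\ll |\cD|^{-1/2}(\log N)^{3/2}+V^{-1/4}N^{o(1)}
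\ll 2^{-\omega/2}(\log N)^2.\]
By Lemma \ref{L1} we have $W(\alpha,N)\ll N^{3/4}2^{-\omega/4}(\log N)^{5/2}$. This
proves the theorem, since $(\log 2)/32000>1/50000$.
\end{proof}

\section{The Large Sieve}\label{LSsec}
To save a power of $N$ we need $|\cD|$ to be a power of $N$. The elements of
$\cD$ then have no common multiple of manageable size, and we work instead with
two of them at a time. We choose
\[k=\lceil 400/\ep\rceil,\qquad P=N^{1/k},\qquad V=P^{1/(50k)},\qquad D=V^{1/2},\]
so that \eqref{par} holds. We let $\cD$ be the set of primes in $(D,2D]$, and use
Lemma \ref{L3} with $L=1$.

The tool we need is Young's inequality \cite[Theorem 1.2]{Young}. After summation
over dyadic ranges it states that
\begin{equation}\label{Y}
\sum_{\ell\le Q}\;\sum_{\substack{u\bmod\ell\\(u,\ell)=1}}
\Bigg|\sum_{\substack{gc\le Z,\ (g,c)=1\\(gc,\ell)=1}}
x_{g,c}\,e_\ell(ug\overline{c})\Bigg|^2
\ll_\theta(Q^2+Z)^{1+\theta}\sum_{g,c}|x_{g,c}|^2
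\end{equation}
for any $\theta>0$ and any complex $x_{g,c}$, where $g$ and $c$ are positive
integers.

\begin{lemma}\label{L6}
For each $p\in\cP$ let $\Theta_p$ be a function on $\Z/p\Z$ with mean zero and
$|\Theta_p|\le 1$. Then there are at most $NP^2$ reduced fractions $t=g/c$ with
$0<g<c\le 3VNP^{1/2}$ for which
\begin{equation}\label{bias}
\Bigg|\sum_{p\nmid gc}\Theta_p(t)\Bigg|\ge V^{-17}|\cP|.
\end{equation}
\end{lemma}
\begin{proof}
Let $\sigma(t)$ be the $k$th elementary symmetric function of the numbers
$\Theta_p(t)$ with $p\nmid gc$, and let $s_i$ be their $i$th power sum. By Newton's
identities, $k!\,\sigma(t)-s_1^k$ is a fixed linear combination of products
$s_{i_1}\cdots s_{i_r}$ with $i_1+\dots+i_r=k$ and some index at least 2. Since
$|s_i|\le|\cP|$, it follows from \eqref{bias} that
\[k!\,\sigma(t)=s_1^k\left\{1+O(|\cP|/|s_1|^2)\right\}=s_1^k\{1+o(1)\}.\]
Thus $|\sigma(t)|\gg V^{-17k}|\cP|^k$ for the fractions in question.

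Let $\ell$ run over products of $k$ distinct primes from $\cP$, so that
$\ell\le 2^kN$. As each $\Theta_p$ has mean zero, we have
\[\prod_{p\mid\ell}\Theta_p(y)
=\sum_{\substack{u\bmod\ell\\(u,\ell)=1}}v(\ell,u)e_\ell(uy),
\qquad\sum_u|v(\ell,u)|^2\le 1.\]
Moreover $\sigma(t)$ is the sum of these products, at $y=t$, over those $\ell$
coprime to $gc$. The dual form of \eqref{Y}, with $Z=9V^2N^2P$, therefore gives
\[\sum_t|\sigma(t)|^2\le N^{2+o(1)}V^2P|\cP|^k.\]
Since $|\cP|^k=N^{1+o(1)}$, the number of fractions satisfying \eqref{bias} is at
most $N^{1+o(1)}PV^{34k+2}\le NP^2$.
\end{proof}

We call $\alpha\in[0,1)$ \emph{exceptional} if it satisfies \eqref{M} and
\[W(\alpha,N)>N^{3/4}V^{-1/10}.\]

\begin{lemma}\label{L7}
There is a set $\cB$ of at most $NP^{75}$ fractions, not depending on $\alpha$,
such that every exceptional $\alpha$ has $t_h\in\cB$ for at least $NP^{-2}$
regular values of $h$.
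\end{lemma}
\begin{proof}
Let $\alpha$ be exceptional, and take $\beta,\gamma$ from Lemma \ref{L1}, so that
\[\E_{h,p}|\E_d\phi(dph)|\ge V^{-1/5}N^{-o(1)}.\]
Lemma \ref{L2} now reads $\E|\phi|^2\le N^{o(1)}$.

Let $\Phi^\flat_{d,p,h}$ equal $\Phi_{d,p,h}$ where the latter has modulus at most
$V^8$, and zero elsewhere. Put $F(d,p,h)=\Phi^\flat_{d,p,h}(t_h)$ if $h$ is regular,
$d\nmid c_h$ and $p\nmid g_hc_h$, and put $F(d,p,h)=0$ otherwise. The triples
failing one of these three conditions form a proportion at most
$V^{-1/2}N^{o(1)}$, and so contribute at most $V^{-1/4}N^{o(1)}$ to $\E|\phi|$. Any
other triple affected by the truncation has $|\phi|\gg V^8$ by Lemma \ref{L4}, and
these contribute at most $V^{-8}N^{o(1)}$. Applying Lemma \ref{L4} to the
remaining triples, we find that
\[\E_{h,p}|\E_dF(d,p,h)|\ge V^{-1/5}N^{-o(1)},\qquad \E|F|^2\le N^{o(1)}.\]
By Cauchy's inequality,
\[\E_{d,d'}\,\E_{h,p}\,F(d,p,h)\overline{F(d',p,h)}\ge V^{-2/5}N^{-o(1)},\]
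and the terms with $d=d'$ contribute at most $V^{-1/2}N^{o(1)}$. We may therefore
fix $d\ne d'$ so that the average over $h$ and $p$ has modulus at least
$4V^{-1/2}$. As $|F|\le V^8$, there are at least $HV^{-17}\ge NP^{-2}$ values of $h$
with
\begin{equation}\label{corr}
\left|\E_p\,F(d,p,h)\overline{F(d',p,h)}\right|\ge 2V^{-1/2}.
\end{equation}
Each of them is regular and has $(dd',c_h)=1$.

For such an $h$, the fourth moment in Lemma \ref{L5} gives
$\E_y|\Phi-\Phi^\flat|^2\ll V^{-3}$. With the other two bounds of that lemma, this
shows that the function
$G_p=\Phi^\flat_{d,p,h}\overline{\Phi^\flat_{d',p,h}}$ has mean $O(V^{-3/2})$. The
functions
\[\Theta_p=\tfrac12V^{-16}\left(G_p-\E_yG_p(y)\right)\]
satisfy the hypotheses of Lemma \ref{L6}, and \eqref{corr} implies \eqref{bias}
for $t=t_h$.

The family $(\Theta_p)_{p\in\cP}$ is determined by $d$ and $d'$, one of the boxes,
and two residues modulo $4dd'$. So at most $P^{73}$ families occur, even as
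$\alpha$ varies. We take $\cB$ to be the union of the corresponding sets of
fractions from Lemma \ref{L6}.
\end{proof}

It remains to show that $\cB$ cannot accommodate many different $\alpha$.

\begin{proof}[Proof of Theorem \ref{few}]
Let $\cA$ be a maximal $N^{-3}$-separated set of exceptional numbers, and let
$R=|\cA|$. We may assume that $R\ge 1$. For $\alpha\in\cA$ let $\cB_\alpha$ be the
set of its fractions $t_h$ which lie in $\cB$, so that
$NP^{-2}\le|\cB_\alpha|\le N$. With $Y=2P^{79}$, Cauchy's inequality gives
\[\sum_{\alpha,\alpha'\in\cA}|\cB_\alpha\cap\cB_{\alpha'}|
\ge\frac{(RNP^{-2})^2}{|\cB|}\ge\frac{2R^2N}{Y}.\]
We can thus fix $\alpha$ so that $|\cB_\alpha\cap\cB_{\alpha'}|\ge N/Y$ for at least
$R/Y$ elements $\alpha'\in\cA$. Note that $Y\ll N^{\eta/5}$.

For such an $\alpha'$ consider the lattice of points
\[\left(h/N,\ h'/N,\ N^2(6\alpha h-6\alpha'h'-n)\right),\qquad (h,h',n)\in\Z^3.\]
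It has determinant 1, and by \eqref{det} it has at least $N/Y$ points in
$[-2,2]^3$. If $\mu_1\le\mu_2\le\mu_3$ are its successive minima, then
$\mu_1\mu_2\mu_3\gg 1$ and so
\[N/Y\ll\prod_{i=1}^3(1+\mu_i^{-1})\ll 1+\mu_1^{-1}+(\mu_1\mu_2)^{-1}.\]

Suppose that $\mu_1\mu_2\ll Y/N$. Then two independent lattice vectors have a
vector product of length $O(Y/N)$. Up to sign and order its components are
\[u/N^2,\qquad N(6\alpha u-n_1),\qquad N(6\alpha'u-n_2),\]
for integers $u,n_1,n_2$ which do not all vanish. If $u=0$ the length would be at
least $N$. Hence $0<|u|\ll YN$ and $\|6\alpha u\|\ll YN^{-2}$, contrary to
\eqref{M} and \eqref{sep}.

We must therefore have $\mu_1\ll Y/N$. This produces a non-zero triple with
\[h,h',n\ll Y,\qquad 6\alpha h-6\alpha'h'-n\ll YN^{-3},\]
and \eqref{sep} shows that $h'\ne 0$. There are $O(Y^3)$ such triples, and each
confines $\alpha'$ to an interval containing $O(Y)$ elements of $\cA$. It follows
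that $R/Y\ll Y^4$, whence $R\ll P^{395}$ and $2R\le N^\ep$.

By the maximality of $\cA$, the exceptional numbers are covered by $2R$ intervals
of length $N^{-3}$. Finally $V^{1/10}=N^{1/(500k^2)}$, and
$500k^2\le 10^8\ep^{-2}$ since $k\le 401/\ep$.
\end{proof}

\section{Deduction of Theorems \ref{alg} and \ref{dim}}
Suppose that $\alpha$ has irrationality exponent $\mu<3$, and fix $\nu$ with
$\mu-1<\nu<2$. The denominators of its convergents satisfy $q_{n+1}\le q_n^\nu$ for
large $n$. For large $N$, the first denominator which is at least $N^{1+\eta}$ is
thus at most $N^{(1+\eta)\nu}$. So \eqref{M} holds for all large $N$, provided that
$(1+\eta)\nu\le 2-\eta$, and Theorem \ref{all} applies. When $\alpha$ is algebraic,
Roth's theorem lets us take $\nu=5/4$ and $\eta=1/3$. This gives Theorem \ref{alg},
with $c=1/150000$.

For Theorem \ref{dim}, let $\mathcal{X}_\eta$ be the set of $\alpha\in[0,1)$ which
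satisfy \eqref{M} for all large $N$, but for which no bound
$W(\alpha,N)\ll_\alpha N^{3/4-\delta}$ with $\delta>0$ holds. Fix $\ep\le\eta$.
Since $W(\alpha,N)$ is non-decreasing in $N$, Theorem \ref{few} shows that each
$\alpha\in\mathcal{X}_\eta$ lies in $\cE(2^n)$ for infinitely many $n$. The series
$\sum_n2^{n\ep}2^{-3ns}$ converges for $s>\ep/3$, so $\mathcal{X}_\eta$ has
Hausdorff dimension at most $\ep/3$. As $\ep$ is arbitrary the dimension is zero.
We take $\mathcal{X}$ to be the union of the integer translates of
$\mathcal{X}_{1/2},\mathcal{X}_{1/3},\dots$

\section{Two Further Consequences}
For a pure cube the bound of Theorem \ref{all} combines with the classical major
arc approximation, to give an estimate valid for every real $\alpha$.

\begin{corollary}
If $(a,q)=1$, $1\le q\le N^{3/2}$ and $|q\alpha-a|\le N^{-3/2}$, then
\[\sum_{n\le N}e(\alpha n^3)\ll\frac{N}{(q+N^3|q\alpha-a|)^{1/3}}
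+N^{3/4}\exp\left(-\frac{\log N}{150000\log\log N}\right).\]
\end{corollary}
\begin{proof}
By Dirichlet's theorem there is a reduced fraction $a'/q'$ with $q'\le N^{5/3}$
and $|q'\alpha-a'|\le N^{-5/3}$. If $q'\ge N^{4/3}$ we use Theorem \ref{all} with
$\eta=1/3$. Otherwise $|aq'-a'q|\le 2N^{-1/6}$, so for large $N$ the two fractions
are equal, and $Z=q+N^3|q\alpha-a|$ is at most $2N^{4/3}$. By \cite[Lemma 2.8 and
Theorems 4.1 and 4.2]{Vbook} the sum is $O_\ep(NZ^{-1/3}+Z^{1/2+\ep})$, which is
enough.
\end{proof}

The set $\cE(N)$ is too small to matter when the leading coefficient is averaged.
We illustrate this with the quartic sums considered in \cite{HB4}.

\begin{corollary}
Let $0<\eta\le 1$. There is a $\delta=\delta(\eta)>0$ such that
\[\sum_{n\le N}e(\alpha n^4)\ll_\eta N^{7/8-\delta}\]
whenever $|\alpha-a/q|\le q^{-2}$ with $(a,q)=1$ and
$N^{1+\eta}\le q\le N^{3-\eta}$.
\end{corollary}
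\begin{proof}
One differencing bounds the square of the sum by
$O(N+\sum_{m\le N}W(4\alpha m,N))$. Two further differencings, together with
\eqref{minsum}, give
\[\sum_{m\le N}W(4\alpha m,N)^4
\ll N^4+N\sum_{m,u,v\le N}\min(N,\|24\alpha muv\|^{-1})\le N^{4+o(1)}.\]
We apply Theorem \ref{few} to $\{4\alpha m\}$, with both of its parameters equal
to $\eta/4$. If its Diophantine hypothesis fails, Dirichlet's theorem gives
$q'<N^{1+\eta/4}$ with $\|4\alpha mq'\|\le N^{\eta/4-2}$. By \eqref{bohr} and the
divisor bound this happens for at most $N^{1-\eta/2+o(1)}$ values of $m$. By
\eqref{sep}, each interval of $\cE(N)$ contains $\{4\alpha m\}$ for at most one
$m\le N$. H\"older's inequality shows that these two kinds of $m$ contribute at
most $N^{7/4-3\eta/8+o(1)}$ to $\sum_m W(4\alpha m,N)$. Theorem \ref{few} saves a
power of $N$ for every other $m$.
\end{proof}

\end{document}
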